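# Future Stability of Flat Cosmologies with Decelerated Expansion

Claude

*Autonomous unpublished manuscript*

## Abstract

We study the Einstein equations coupled to a scalar field with exponential potential near the flat FLRW solutions whose scale factor is the $p$-th power of proper time, $0<p<1$. In suitable variables the linear part is a diagonal system of weakly dissipative wave equations, which Bessel functions solve explicitly.

This representation leads to nonlinear future stability without symmetry assumptions. For spatial slices $\mathbb R^3$ we treat compactly supported perturbations for all $0<p<1$, including the massless scalar field, and general Sobolev perturbations for $1/3<p<1$.

For slices $\mathbb T^3$ we extend the known range $p>2/3$ to $p>1/2$, and show that the value $1/2$ is sharp.

## 1 Introduction

Let $\Sigma$ be $\mathbb R^3$ or $\mathbb T^3=\mathbb R^3/(2\pi\mathbb Z)^3$. On $[1,\infty)\times\Sigma$ we consider

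$$\operatorname{Ric}(\mathbf g)=d\phi\otimes d\phi+V(\phi)\,\mathbf g,\qquad \Box_{\mathbf g}\phi=V'(\phi),\tag{1.1}$$

where

$$V(\phi)=\tfrac{\mu(\mu-1)}2\,e^{-(\mu+2)\phi/\kappa},\qquad \kappa=\sqrt{\mu(\mu+2)/2},\qquad \mu>0.$$

Any other amplitude of the same sign is reduced to this one by shifting $\phi$. The system has the Friedmann–Lemaître–Robertson–Walker (FLRW) solution

$$\mathbf g=t^\mu(-dt^2+dx^2),\qquad \phi=\kappa\log t.\tag{1.2}$$

Its scale factor grows like the power $p=\mu/(\mu+2)<1$ of proper time, so the expansion is decelerated. For $\mu=1$, i.e. $p=1/3$, the potential vanishes and the matter is a massless scalar field. We ask whether (1.2) is stable towards the future.

**I.** For accelerated expansion, $p>1$, stability was proved in [HR07] for special exponents and in [Rin09a] in general. For decelerated expansion the closest result is due to L. Bernhardt [Ber25]. It gives future stability of (1.2) on $\mathbb T^3$ for $2/3<p<1$, and leaves open the smaller exponents and the non-compact case.

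On $\mathbb R^3$, M. Taylor [Tay24] proved stability of a decelerated FLRW solution of the Einstein–massless Vlasov system in spherical symmetry. Linear waves on the backgrounds (1.2) are studied in [Hag25]. We know of no earlier nonlinear stability theorem without symmetry for (1.2) on $\mathbb R^3$, for any $p<1$.

**II.** The wave equation of the metric (1.2) is

$$v_{tt}+\frac\mu t v_t-\Delta v=0.\tag{1.3}$$

J. Wirth [Wir04] wrote its Fourier multipliers in terms of Bessel functions and estimated them in separate zones of the phase space. This explains the decay $t^{-m/2}$ of the energy norm, where

$$m=\min\{\mu,2\}.$$

The representation has since been applied to scalar semilinear problems, see e.g. [DAb20]. Bessel functions are also familiar from linear cosmological perturbation theory [LS92].

We apply Wirth's method to the full system (1.1). Besides (1.3) we meet two equations with negative mass terms, whose solutions can grow like $t$ and $t^2$. This growth takes place only in the zone $t|\xi|\le1$, and there the coordinate conditions exclude it. The use of coordinate conditions to improve estimates for particular components goes back to [LR10], where it serves a different purpose.

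**III.** For integral $\mu$, system (1.1) is a Kaluza–Klein reduction of the vacuum equations on a hyperbolic space of dimension $\mu$. Such reductions are well known, cf. [AH07], and a toroidal one was used in [HR07]. The reduction suggests our coordinates, see the Appendix. The proofs are four-dimensional and hold for real $\mu$.

**IV.** Our results are the following. Stability includes future causal geodesic completeness.

| $\Sigma$ | perturbations | range | result |
|---|---|---|---|
| $\mathbb R^3$ | Sobolev | $1/3<p<1$ | stable (Theorem 4.1) |
| $\mathbb R^3$ | compactly supported | $0<p<1$ | stable (Theorem 4.2) |
| $\mathbb T^3$ | Sobolev | $1/2<p<1$ | stable (Theorem 4.3) |
| $\mathbb T^3$ | Sobolev | $0<p\le1/2$ | Theorem 4.3 fails (Theorem 4.4) |

The threshold $p=1/2$ is the critical value $\mu=2$ of [Wir04]. Section 2 derives the diagonal system and its multipliers, Section 3 contains the linear estimates, and Section 4 the nonlinear theorems.

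Greek indices run from $0$ to $3$, with $x^0=t$, and Latin indices from $1$ to $3$. We write $\nabla$ for the spatial gradient, $\partial=(\partial_t,\nabla)$, and $\|\cdot\|_r$ for the norm of $L_r(\Sigma)$. Constants may depend on $\mu$.

## 2 Multiplier Representation

**Initial data.** We prescribe at $t=1$ a smooth metric $\mathbf g_0$, a second fundamental form $K$, and the value $\phi_0$ and normal derivative $\phi_1$ of the field. They satisfy the constraints

$$\operatorname{Scal}(\mathbf g_0)-|K|^2+(\operatorname{tr}K)^2=\phi_1^2+|d\phi_0|^2+2V(\phi_0),\qquad \operatorname{div}K-d\operatorname{tr}K=\phi_1\,d\phi_0 .$$

With $N=6$ and the Euclidean metric $I$, their distance from (1.2) is

$$\varepsilon=\|\mathbf g_0-I\|_{H^{N+1}}+\|\phi_0\|_{H^{N+1}}+\|K-\tfrac\mu2I\|_{H^N}+\|\phi_1-\kappa\|_{H^N}.$$

There are many such data, including compactly supported perturbations. Indeed, any $\mathbf g_0$ close to $I$ is completed by

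$$K=\tfrac\mu2\mathbf g_0,\qquad \phi_0=0,\qquad \phi_1=\big(\kappa^2+\operatorname{Scal}(\mathbf g_0)\big)^{1/2}.\tag{2.1}$$

**Conformal change.** Put $\mathbf g=R^\mu g$ and $\phi=\kappa\log R$, and let $D$ be the connection of $g$. Define

$$\mathcal R=\operatorname{Ric}(g)-\frac\mu R D^2R,\qquad \mathcal S=\Box_g\log R+\mu\, g^{-1}(d\log R,d\log R)+\frac{\mu-1}{R^2}.$$

The transformation law of the Ricci tensor gives

$$\operatorname{Ric}(\mathbf g)-d\phi\otimes d\phi-V\mathbf g=\mathcal R-\tfrac\mu2\mathcal S g,\qquad \Box_{\mathbf g}\phi-V'(\phi)=\kappa R^{-\mu}\mathcal S.\tag{2.2}$$

So (1.1) means $\mathcal R=0$, $\mathcal S=0$. The solution (1.2) becomes the Minkowski metric $g=\eta$ with $R=t$.

**Choice of coordinates.** Write $R=te^\psi$ and

$$\Gamma_\alpha=g^{\beta\gamma}\big(\partial_\beta g_{\gamma\alpha}-\tfrac12\partial_\alpha g_{\beta\gamma}\big),\qquad W_\alpha=\delta^0_\alpha+e^{-2\psi}g_{0\alpha},\qquad C_\alpha=\Gamma_\alpha-\mu\,\partial_\alpha\psi-\frac\mu tW_\alpha .$$

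Our coordinate condition is $C=0$. We solve the reduced system

$$\mathcal R_{\alpha\beta}=D_{(\alpha}C_{\beta)},\qquad \mathcal S=-g^{-1}(C,d\log R).\tag{2.3}$$

Recall that

$$\operatorname{Ric}(g)_{\alpha\beta}=-\tfrac12g^{\gamma\delta}\partial_\gamma\partial_\delta g_{\alpha\beta}+D_{(\alpha}\Gamma_{\beta)}+Q_{\alpha\beta},$$

with $Q$ a quadratic form in $\partial g$ whose coefficients depend smoothly on $g$. Moreover

$$R^{-1}D_\alpha D_\beta R=D_\alpha D_\beta\psi-t^{-1}\Gamma^0_{\alpha\beta}+2t^{-1}\delta^0_{(\alpha}\partial_{\beta)}\psi+\partial_\alpha\psi\,\partial_\beta\psi .$$

The Hessian of $\psi$ cancels, and (2.3) reads

$$-\tfrac12g^{\gamma\delta}\partial_\gamma\partial_\delta g_{\alpha\beta}+\frac\mu t\Big(D_{(\alpha}W_{\beta)}+\Gamma^0_{\alpha\beta}-2\delta^0_{(\alpha}\partial_{\beta)}\psi\Big)-\frac\mu{t^2}\delta^0_{(\alpha}W_{\beta)}=\mu\,\partial_\alpha\psi\,\partial_\beta\psi-Q_{\alpha\beta},\tag{2.4a}$$

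$$-g^{\gamma\delta}\partial_\gamma\partial_\delta\psi+\frac\mu te^{-2\psi}\partial_t\psi+\frac{g^{00}+e^{-2\psi}}{t^2}=0.\tag{2.4b}$$

At $t=1$ we choose $g_{00}=-1$ and $g_{0i}=0$. The geometric data then determine $g_{ij}$, $\psi$ and their time derivatives, and $C=0$ determines $\partial_tg_{0\alpha}$.

The usual argument [Rin09b] shows that the solution of (2.4) solves (1.1). By (2.2), (2.3) and the contracted Bianchi identity, $C$ satisfies a homogeneous linear wave system. The constraints and $C|_{t=1}=0$ give $\partial_tC|_{t=1}=0$. Hence $C\equiv0$.

**Diagonal form.** Let $g=\eta+h$ and

$$P_\ell=\partial_t^2+\frac\mu t\partial_t-\Delta-\frac{\ell(\ell+\mu-1)}{t^2},\qquad \ell=0,1,2.$$

To first order we have

$$W_\alpha=h_{0\alpha}+2\psi\delta^0_\alpha,\qquad \Gamma^0_{\alpha\beta}=\tfrac12\partial_th_{\alpha\beta}-\partial_{(\alpha}h_{\beta)0},\qquad g^{00}+e^{-2\psi}=-W_0 .$$

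The large bracket in (2.4a) therefore linearizes to $\frac12\partial_th_{\alpha\beta}$, and the linearized system is

$$P_0h_{ij}=0,\qquad P_0h_{0i}=\frac\mu{t^2}W_i,\qquad P_0h_{00}=\frac{2\mu}{t^2}W_0,\qquad P_0\psi=\frac1{t^2}W_0 .$$

It is diagonalized by the unknowns

$$U^{(0)}=(h_{ij},\zeta),\quad \zeta=\psi-\frac{W_0}{2(\mu+1)},\qquad U^{(1)}=(W_1,W_2,W_3),\qquad U^{(2)}=W_0 .$$

Here $W$ is the exact nonlinear expression. The map $(h,\psi)\mapsto U=(U^{(0)},U^{(1)},U^{(2)})$ is a diffeomorphism near $0$, and

$$|U|\approx|t^{-\mu}\mathbf g-\eta|+|\phi-\kappa\log t|.$$

The linear parts of $\Gamma_\alpha$ are

$$\Gamma_0=\partial_jh_{0j}-\tfrac12\partial_t(h_{00}+h_{jj}),\qquad \Gamma_i=-\partial_th_{0i}+\partial_jh_{ij}-\tfrac12\partial_i(h_{jj}-h_{00}).$$

We insert them into $C=0$, and divide (2.4) by $-g^{00}$. Note that the terms of (2.4) with factor $t^{-2}$ vanish when $W=0$, and so does $g^{0j}$. This proves the following statement.

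**Proposition 2.1.** *There is $\delta_0>0$ such that, for $|U|\le\delta_0$, system (2.4) takes the form*

$$P_\ell U^{(\ell)}=F^{(\ell)},\qquad F=a^{j\alpha}(U)\partial_j\partial_\alpha U+\mathcal N,\tag{2.5}$$

$$\mathcal N=q(U)(\partial U,\partial U)+t^{-1}b(U)\partial U+t^{-2}c(U)W,$$

*and the condition $C=0$ takes the form*

$$\Big(\partial_t+\frac\mu t\Big)W_i=\partial_jh_{ij}-\partial_i\big(\tfrac12h_{jj}+(\mu+1)\zeta\big)+G_i,\tag{2.6a}$$

$$\Big(\partial_t+\frac{\mu+1}t\Big)W_0=\frac{\mu+1}\mu\Big(\partial_jW_j-\partial_t\big(\tfrac12h_{jj}+(\mu-1)\zeta\big)\Big)+G_0,\tag{2.6b}$$

*with $G=d(U)\partial U$. All coefficients are smooth, and $a,b,c,d$ vanish at $U=0$. The $a^{j\alpha}$ are scalar, with $a^{jk}=a^{kj}$ and $a^{j0}=O(|W|)$.*

The data satisfy $\|U(1)\|_{H^{N+1}}+\|\partial_tU(1)\|_{H^N}\lesssim\varepsilon$. By the standard local theory [Rin09b], a unique smooth solution exists as long as these norms stay bounded and $|U|$ stays below $\delta_0$.

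**Reduction to Bessel's equation.** We proceed as in [Wir04]. Let $P_\ell v=0$, and put $\tau=t|\xi|$ and $\rho=(1-\mu)/2$. Since $\rho^2+\ell(\ell+\mu-1)=(\ell-\rho)^2$, the function $\tau^{-\rho}\hat v$ solves Bessel's equation of order $\ell-\rho$ in $\tau$.

Let $y_1,y_2$ be $\tau^\rho$ times two independent solutions of that equation. Then

$$\begin{pmatrix}|\xi|\hat v\\ \hat v_t\end{pmatrix}(t)=\Phi(t|\xi|)\,\Phi(s|\xi|)^{-1}\begin{pmatrix}|\xi|\hat v\\ \hat v_t\end{pmatrix}(s),\qquad \Phi=\begin{pmatrix}y_1&y_2\\ y_1'&y_2'\end{pmatrix},\tag{2.7}$$

and $\det\Phi(\tau)$ is a non-zero multiple of $\tau^{-\mu}$.

## 3 Estimates

We need the following facts from [Wat22].

**Proposition 3.1.**

1. *The Hankel functions $\mathcal H^\pm_\nu$ and their derivatives are $O(\tau^{-1/2})$ for $\tau\ge1$.*
2. *The functions $\tau^{-\nu}\mathcal J_\nu(\tau)$ and $\mathcal Y_0(\tau)-\frac2\pi\mathcal J_0(\tau)\log\tau$ are entire.*
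3. *For $\nu>0$ and $0<\tau\le1$ we have $|\mathcal Y_\nu|+|\tau\mathcal Y_\nu'|\lesssim\tau^{-\nu}$.*

### 3.1 $L_2$ Estimates for the Linear System

In this subsection $\Sigma=\mathbb R^3$. We use the zones

$$Z_1=\{t|\xi|\ge1\},\qquad Z_2=\{t|\xi|\le1\},$$

and the quantity $e[v](t,\xi)=|\hat v_t|+(|\xi|+t^{-1})|\hat v|$.

**Lemma 3.2.** *Let $P_\ell v=0$ and $1\le s\le t$. Then*

$$e[v](t,\xi)\lesssim(s/t)^{m/2}\,e[v](s,\xi)$$

*in each of the following cases:*

1. *$(s,\xi)\in Z_1$;*
2. *$(t,\xi)\in Z_2$ and $\ell=0$;*
3. *$(t,\xi)\in Z_2$ and $t\le2s$.*

*Proof.* In case 1 take $y_{1,2}=\tau^\rho\mathcal H^\pm_{\ell-\rho}$. Then $\Phi=O(\tau^{-\mu/2})$ and $\Phi^{-1}=O(\tau^{\mu/2})$, so (2.7) gives the factor $(s/t)^{\mu/2}$.

In case 2 take $y_1=\tau^\rho\mathcal J_{-\rho}$. Take $y_2=\tau^\rho\mathcal J_\rho$ if $\mu<1$, and $y_2=\tau^\rho\mathcal Y_{-\rho}$ if $\mu>1$. Then

$$|y_1|+|\tau y_1'|\lesssim1,\qquad |y_2|+|\tau y_2'|\lesssim\tau^{1-\mu}.$$

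By (2.7), the propagator of $(\hat v,t\hat v_t)$ is $O(1+(t/s)^{1-\mu})$. If $\mu=1$, the choice $y_2=\mathcal Y_0-\frac2\pi\log(s|\xi|)\mathcal J_0$ gives $O(1+\log(t/s))$ instead. Since $e[v]\approx t^{-1}|(\hat v,t\hat v_t)|$ in $Z_2$, both bounds imply the claim.

In case 3 the first order system for $(\hat v/t,\hat v_t)$ has coefficients $O(1/t)$, and Gronwall's inequality applies. $\square$

Case 2 is false for $\ell=1,2$, where solutions grow like $t^\ell$. The next lemma shows that (2.6) removes this growth. Put

$$E_0(t)=\|\partial U\|_2+t^{-1}\|U\|_2 .$$

**Lemma 3.3.** *Let $U$ satisfy $P_\ell U^{(\ell)}=F^{(\ell)}$ and (2.6), with arbitrary $F$ and $G$. Then*

$$t^{m/2}E_0(t)\lesssim E_0(1)+\int_1^ts^{m/2}\big(\|F(s)\|_2+s^{-1}\|G(s)\|_2\big)\,ds .$$

*Proof.* By Plancherel's theorem and Minkowski's inequality it suffices to show, for fixed $\xi$, that

$$t^{m/2}e[U](t)\lesssim B(t):=e[U](1)+\int_1^ts^{m/2}\big(|\hat F|+s^{-1}|\hat G|\big)\,ds .$$

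$\boxed{Z_2}$ Case 2 of Lemma 3.2 and Duhamel's formula give $t^{m/2}e[U^{(0)}]\lesssim B(t)$. Integrating (2.6a), we get

$$|\hat W_i(t)|\lesssim t^{-\mu}|\hat W_i(1)|+\int_1^t(s/t)^\mu\big(e[U^{(0)}]+|\hat G|\big)\,ds\lesssim t^{1-m/2}B(t).$$

Since $|\xi|\le1/s$ for $s\le t$, it follows that $|\xi||\hat W_i(s)|\lesssim s^{-m/2}B(s)$. The same integration of (2.6b) then gives $|\hat W_0(t)|\lesssim t^{1-m/2}B(t)$.

It remains to bound $\partial_t\hat W$. For $t\le2$ we use case 3 and Duhamel's formula, starting at time $1$. For $t>2$, equations (2.6) and the bounds just proved yield

$$\int_{t/2}^t|\partial_s\hat W|\,\frac{ds}s\lesssim t^{-m/2}B(t).$$

Thus $e[U](s_0)\lesssim t^{-m/2}B(t)$ for some $s_0\in[t/2,t]$. We apply case 3 and Duhamel's formula from $s_0$ to $t$.

$\boxed{Z_1}$ The claim holds at the time $\max\{1,|\xi|^{-1}\}$, either trivially or by the first part. From there on, case 1 and Duhamel's formula apply to all components. $\square$

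### 3.2 Energy Estimates and Geodesics

Now $\Sigma$ is $\mathbb R^3$ or $\mathbb T^3$, and $U$ is a solution with $|U|\le\delta_0$. We decrease $\delta_0$ if necessary. For $0\le n\le\mu$ put

$$L_n=\partial_t^2+\frac{\mu-n}t\partial_t-\Delta-a^{j\alpha}\partial_j\partial_\alpha,\qquad \mathcal E[v]^2=\int_\Sigma v_t^2+(\delta^{jk}+a^{jk})\partial_jv\,\partial_kv\;dx .$$

Then $\mathcal E[v]\approx\|\partial v\|_2$. Multiplying $L_nv$ by $v_t$ and integrating by parts, we obtain

$$\frac d{dt}\mathcal E[v]\lesssim\|\partial U\|_\infty\mathcal E[v]+\|L_nv\|_2 ,\tag{3.1}$$

because the damping term has a favourable sign. If $n=\mu$ there is no damping term, and (3.1) holds for the modulus of the left side.

For $v=t^{n/2}w$ we have, as in [Wir04, Appendix A.2],

$$t^{n/2}(P_0-a^{j\alpha}\partial_j\partial_\alpha)w=L_nv+\frac{n(n+2-2\mu)}{4t^2}v+\frac n{2t}a^{j0}\partial_jv .\tag{3.2}$$

Together, (3.1) and (3.2) prove the following.

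**Lemma 3.4.** *Let $(P_0-a^{j\alpha}\partial_j\partial_\alpha)w=f$ and $v=t^{n/2}w$. Put $\Lambda=\|\partial U\|_\infty+t^{-1}\|W\|_\infty$. Then*

$$\frac d{dt}\mathcal E[v]\lesssim\Lambda\,\mathcal E[v]+t^{-2}\|v\|_2+t^{n/2}\|f\|_2 .$$

*For $n=\mu$ the same bound holds for $|\frac d{dt}\mathcal E[v]|$.*

We apply this mainly to $w=\nabla^\beta U$ with $1\le|\beta|\le N$. By (2.5),

$$f=[\nabla^\beta,a^{j\alpha}]\partial_j\partial_\alpha U+\nabla^\beta\mathcal N+O\big(t^{-2}|\nabla^\beta U|\big).\tag{3.3}$$

The last term comes from the masses. Since it carries a derivative, it is bounded by the energy times the integrable factor $t^{-2}$. This is why Lemma 3.3 is needed only at the lowest order.

**Lemma 3.5.** *If $U$ exists for all $t\ge1$, with $|U|\le\delta_0$ and $\int_1^\infty\|\partial U\|_\infty dt<\infty$, then $\mathbf g$ is future causally geodesically complete.*

*Proof.* Let $x(s)$ be an affinely parameterized, future inextendible causal geodesic. The light cones are uniformly close to those of $\eta$. Hence $|\dot x|\lesssim\dot t$, and $t\to\infty$ along the geodesic. The geodesic equation of $\mathbf g=t^\mu e^{\mu\psi}g$ gives

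$$\ddot t=-\frac\mu t\dot t^2+\frac\mu{2t}\,g^{00}g(\dot x,\dot x)+O(|\partial U|)\,\dot t^2 .$$

The reverse Cauchy–Schwarz inequality says that $g^{00}g(\dot x,\dot x)\le\dot t^2$. So $\frac d{dt}\log\dot t\lesssim\|\partial U\|_\infty$. Thus $\dot t$ is bounded, and $s\to\infty$. $\square$

## 4 Nonlinear Problems

We call a solution *global* if $U$ exists on $[1,\infty)\times\Sigma$ and $\mathbf g$ is future causally geodesically complete. In the next three theorems, completeness follows from the stated estimates and Lemma 3.5.

### 4.1 Sobolev Perturbations on $\mathbb R^3$

We use the Strichartz estimates [KT98] in the following form. For $2<r<\infty$ and any interval $J$ with left endpoint $T$,

$$\big\||v|+|\partial v|\big\|_{L_r(J;L_\infty)}\lesssim\|\partial v(T)\|_{H^2}+\|v_{tt}-\Delta v\|_{L_1(J;H^2)}.\tag{4.1}$$

Indeed, at frequency $\lambda$ the $L_rL_\infty$ estimates for $v$ and $\partial v$ cost $\lambda^{1/2-1/r}$ and $\lambda^{3/2-1/r}$ relative to the energy. Both exponents lie in $(0,2)$, so the dyadic pieces can be summed.

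**Theorem 4.1.** *Let $\Sigma=\mathbb R^3$ and $\mu>1$. If $\varepsilon$ is small enough, the solution is global and*

$$\|U\|_\infty+\|\partial U\|_{H^N}+t^{-1}\|U\|_2\lesssim\varepsilon\,t^{-m/2},\qquad \int_1^\infty\big(\|U\|_\infty+\|\partial U\|_\infty\big)\,dt\lesssim\varepsilon .$$

*Proof.* Put

$$E=\|\partial U\|_{H^N}+t^{-1}\|U\|_2,\qquad Y=t^{m/2}E,\qquad A=\|U\|_\infty+\|\partial U\|_\infty .$$

Note that $\|U\|_\infty\lesssim\|\nabla U\|_{H^1}\le E$. Assume that $Y\le\delta$ and $\int A\,dt\le\delta$ on some interval $[1,t_1]$, with $\delta$ small. We show that both quantities are $O(\varepsilon)$ there, uniformly in $t_1$. A continuity argument then proves the theorem.

The Gagliardo–Nirenberg and Moser inequalities give

$$\|F\|_{H^{N-1}}+\|\mathcal N\|_{H^N}+\|G\|_2+\sum_{|\beta|\le N}\big\|[\nabla^\beta,a^{j\alpha}]\partial_j\partial_\alpha U\big\|_2\lesssim AE .\tag{4.2}$$

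For the commutator we use that each term is a product of $\nabla^i(\nabla a)$ and $\nabla^k(\partial U)$ with $i+k=|\beta|$.

Furthermore

$$Y\approx t^{m/2}E_0+\sum_{1\le|\beta|\le N}\mathcal E[t^{m/2}\nabla^\beta U].$$

We estimate the first term by Lem 3.3, and the sum by Lemma 3.4 with $n=m$ and (3.3). This gives

$$Y(t)\lesssim\varepsilon+\int_1^t\big(A(s)+s^{-2}\big)Y(s)\,ds ,$$

and therefore $Y\lesssim\varepsilon$.

Next let $J=[T,2T]\cap[1,t_1]$. By (2.5) and (4.2),

$$\|U_{tt}-\Delta U\|_{L_1(J;H^2)}\lesssim\int_J(t^{-1}+A)E\,dt\lesssim\varepsilon T^{-m/2}.$$

Hence (4.1) and Hölder's inequality yield

$$\int_JA\,dt\lesssim\varepsilon\,T^{1-1/r-m/2}.$$

Since $m>1$, the exponent is negative for $r$ close to $2$. Summing over $T=1,2,4,\dots$ gives $\int A\,dt\lesssim\varepsilon$. $\square$

### 4.2 Compactly Supported Perturbations

For $\mu\le1$ we need more dispersion, which we obtain from Klainerman's vector fields. Let $X^I$ denote a product of $|I|$ of the fields

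$$\partial_\alpha,\qquad t\partial_t+x\cdot\nabla,\qquad x_i\partial_j-x_j\partial_i,\qquad t\partial_i+x_i\partial_t .$$

Put $\omega=1+|t-|x||$ and $[v]=|\partial v|+|v|/\omega$. For $v$ supported in $|x|\le t+L$ we have, with constants depending on $L$,

$$\|[v]\|_2\lesssim\|\partial v\|_2,\qquad \|[v]\|_\infty\lesssim t^{-1}\sum_{|I|\le2}\|\partial X^Iv\|_2,\qquad \omega|\partial^2v|\lesssim\sum_{|I|\le1}|\partial X^Iv| .\tag{4.3}$$

The first estimate is Lindblad's Hardy inequality [Lin90]. The second follows from the Klainerman–Sobolev inequality and integration along rays from the boundary of the support. For this and the third estimate see [Hör97, Chapter 6].

On the support we also have

$$\omega\lesssim t,\qquad |Xv|\lesssim t|\partial v|,\qquad |X^It^\sigma|\lesssim t^\sigma\quad(\sigma\in\mathbb R).$$

**Theorem 4.2.** *Let $\Sigma=\mathbb R^3$ and $\mu>0$, and let the data agree with those of (1.2) for $|x|\ge L$. If $\varepsilon$ is small enough, depending on $\mu$ and $L$, the solution is global and*

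$$|U|+t|\partial U|\lesssim\varepsilon\,t^{-m/2}(1+\log t)^N .$$

*Proof.* By finite speed of propagation, $U$ is supported in $|x|\le t+L$. Put

$$\tilde U=t^{m/2}U,\qquad Y_j=\sum_{|I|\le j}\|\partial X^I\tilde U\|_2 .$$

Assume $Y_N\le\delta t^{m/4}$ on some interval. By (4.3), for $|I|\le N-2$,

$$[X^I\tilde U]\lesssim\delta\,t^{-1+m/4},\qquad |X^IU|+\omega|\partial X^IU|\lesssim\delta .\tag{4.4}$$

*Lowest order.* By Proposition 2.1 and the last inequality of (4.3),

$$t^{m/2}\big(|F|+t^{-1}|G|\big)\lesssim t^{-m/2}[\tilde U]\sum_{|I|\le1}[X^I\tilde U].$$

The $L_2$ norm of the right side is $O(\delta t^{-1-m/4}Y_0)$. Since $Y_0\lesssim t^{m/2}E_0$, Lemma 3.3 and Gronwall's inequality give $Y_0\lesssim\varepsilon$.

*Higher orders.* By (3.2), for a constant matrix $M$,

$$L_m\tilde U=t^{-2}M\tilde U+t^{m/2}\mathcal N-\tfrac m{2t}a^{j0}\partial_j\tilde U .$$

Let $1\le|I|=j\le N$. Recall that

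$$(\partial_t^2-\Delta)X^I=X^I(\partial_t^2-\Delta)+\sum_{|J|<j}c_JX^J(\partial_t^2-\Delta).$$

Hence $L_mX^I\tilde U$ is a sum of linear and nonlinear terms, which we estimate separately.

The linear terms come from the masses and from commuting with the damping. They are bounded by

$$t^{-2}\sum_{|J|\le j}|X^J\tilde U|+t^{-1}\sum_{|J|<j}|\partial X^J\tilde U| .$$

For $J\ne0$ we use $|Xv|\lesssim t|\partial v|$, and for $J=0$ the Hardy inequality. This shows that their $L_2$ norm is $O(t^{-1}Y_{j-1})$.

Among the nonlinear terms, those with second derivatives have the form $(X^Ja)\,\partial^2X^{J'}\tilde U$, where $|J|+|J'|\le j$ and $|J'|<j$. We apply the last inequality of (4.3) to them. In the other terms we use $t^{-1}\lesssim\omega^{-1}$. In any product, all factors except one carry at most $N-2$ vector fields, so the extra factors in terms of degree three or more are bounded by (4.4). Thus every nonlinear term is bounded by a sum of products

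$$t^{-m/2}[X^J\tilde U]\,[X^{J'}\tilde U],\qquad |J|,|J'|\le j,\quad |J|+|J'|\le j+1 .$$

We estimate the factor of lower order by (4.4) and the other one in $L_2$. The result is $O(\delta t^{-1-m/4}Y_j)$.

Since also $\|\partial U\|_\infty\lesssim\delta t^{-1-m/4}$, inequality (3.1) gives

$$Y_j(t)\lesssim\varepsilon+\int_1^t\big(s^{-1}Y_{j-1}+\delta s^{-1-m/4}Y_j\big)\,ds .$$

By induction, $Y_j\lesssim\varepsilon(1+\log t)^j$. For $\varepsilon\ll\delta$ this improves the assumption on $Y_N$, so the solution exists for all times. The pointwise bound follows from (4.3). $\square$

*Remark* 4.1. For $\mu=1$, Theorem 4.2 is the future stability of the flat FLRW solution of the Einstein–massless scalar field system on $\mathbb R^3$. No null condition is used. The dissipation makes all quadratic terms integrable in time.

### 4.3 Perturbations on $\mathbb T^3$

On the torus there is no dispersion. As in [Ber25], we separate the spatial averages, denoted by a bar, from the oscillating parts. Every small constant $U$ with $W=0$ is an exact solution. It is (1.2) over a nearby flat torus, with rescaled time.

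**Theorem 4.3.** *Let $\Sigma=\mathbb T^3$, $\mu>2$ and $0<\sigma<\mu/2-1$. If $\varepsilon$ is small enough, the solution is global. There is a constant $U_\infty$ with $W_\infty=0$ and $|U_\infty|\lesssim\varepsilon$ such that*

$$\|U-U_\infty\|_\infty+t\|\partial U\|_{H^N}\lesssim\varepsilon\,t^{-\sigma}.$$

*Proof.* Put $E=\|\partial U\|_{H^N}+t^{-1}\|W\|_2$. By Poincaré's inequality $E\approx E_{\rm osc}+E_{\rm av}$, where

$$E_{\rm osc}=\sum_{1\le|\beta|\le N}\|\partial\nabla^\beta U\|_2,\qquad E_{\rm av}=|\partial_t\overline U|+t^{-1}|\overline W| .$$

Assume $\|U\|_\infty\le\delta$ and $E\le\delta t^{-1-\sigma}$ on some interval. Then $\Lambda\lesssim\delta/t$.

*Oscillating part.* For $\beta\neq0$, every term of (3.3) contains a factor $\nabla^\gamma U$ or $\nabla^\gamma\partial U$ with $\gamma\ne0$, and this factor is controlled by $E_{\rm osc}$. The remaining factors contribute $O(\delta/t)$, or $O(t^{-2})$ in the terms carrying $t^{-2}$. As $H^{N-1}$ is an algebra,

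$$\|f\|_2\lesssim(\delta t^{-1}+t^{-2})E_{\rm osc}.$$

Since $\nabla^\beta U$ has mean zero, $\sum_\beta\mathcal E[t^{\mu/2}\nabla^\beta U]\approx t^{\mu/2}E_{\rm osc}$. Lemma 3.4 with $n=\mu$ and Gronwall's inequality give, for small $\delta$,

$$E_{\rm osc}\lesssim\varepsilon\,t^{-\mu/2+O(\delta)}\le\varepsilon\,t^{-1-\sigma}.$$

*Averages.* We integrate by parts in the term $a^{j\alpha}\partial_j\partial_\alpha U$ and find

$$|\overline F|\lesssim E^2+\delta t^{-1}E\lesssim\delta^2t^{-2-\sigma},\qquad |\overline G|\lesssim\delta^2t^{-1-\sigma}.$$

The average of (2.5) for $\ell=0$ is $\partial_t\big(t^\mu\partial_t\overline{U^{(0)}}\big)=t^\mu\overline{F^{(0)}}$. Since $\mu>1+\sigma$, it follows that

$$\big|\partial_t\overline{U^{(0)}}\big|\lesssim(\varepsilon+\delta^2)t^{-1-\sigma}.$$

For $W$ we average (2.6) instead. The linear terms with spatial derivatives drop out, and the right sides are $O((\varepsilon+\delta^2)t^{-1-\sigma})$. Integration gives $|\overline W|\lesssim(\varepsilon+\delta^2)t^{-\sigma}$. The equations themselves then give $|\partial_t\overline W|\lesssim(\varepsilon+\delta^2)t^{-1-\sigma}$.

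Altogether $E\lesssim(\varepsilon+\delta^2)t^{-1-\sigma}$. Integrating $\partial_tU$, we also get $\|U\|_\infty\lesssim\varepsilon+\delta^2$. With $\delta$ a large multiple of $\varepsilon$, both assumptions are improved, and the solution exists for all times.

Finally, $\partial_tU$ is integrable in time, so $U$ converges at the stated rate. The limit is constant with $W_\infty=0$, because $\nabla U$ and $W$ tend to zero. $\square$

The condition $\mu>2$ cannot be weakened.

**Theorem 4.4.** *Let $\Sigma=\mathbb T^3$ and $0<\mu\le2$. There are $\delta>0$ and smooth data with arbitrarily small $\varepsilon$ for which the following holds.*

1. *No solution on $[1,\infty)$ satisfies both $|U|\le\delta$ and $\int_1^\infty\Lambda\,dt<\infty$. In particular the conclusion of Theorem 4.3 fails for every $\sigma>0$.*
2. *If $\mu<2$, no solution on $[1,\infty)$ satisfies $|U|+t|\partial U|\le\delta$.*

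*Proof.* For small $\theta>0$ take the data (2.1) with

$$\mathbf g_0=dx_1^2+e^{2\theta\sin x_1}dx_2^2+e^{-2\theta\sin x_1}dx_3^2 .$$

They are invariant under translations and reflections in $x_2$ and in $x_3$, and under $(x_1,x_2,x_3)\mapsto(-x_1,x_3,x_2)$. System (2.4) is covariant under these maps, so by uniqueness the solution is invariant too. Thus $\partial_2$ and $\partial_3$ are Killing fields, each orthogonal to the other coordinate directions. Moreover

$$w=\tfrac14\log(g_{22}/g_{33})$$

is odd in $x_1$.

Fix $k\in\{2,3\}$ and put $f_k=\frac12\log g_{kk}$. The formulas for warped products give

$$\operatorname{Ric}(g)_{kk}=-g_{kk}\Box_gf_k,\qquad (D^2R)_{kk}=g_{kk}\,g^{-1}(dR,df_k).$$

Hence $\mathcal R=0$ implies $\Box_gw+\mu\,g^{-1}(d\log R,dw)=0$. By $C=0$ this equation is

$$-g^{\alpha\beta}\partial_\alpha\partial_\beta w+\frac\mu te^{-2\psi}\partial_tw=0 .$$

Since $g^{00}+e^{-2\psi}=O(|W|)$, we obtain

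$$(P_0-a^{j\alpha}\partial_j\partial_\alpha)w=O(t^{-1}|W|)\,\partial_tw .$$

Suppose the solution exists for all times with $|U|\le\delta\le\delta_0$. As $w$ has mean zero, $\mathcal E=\mathcal E[t^{\mu/2}w]$ is comparable to $t^{\mu/2}\|\partial w\|_2$. Lemma 3.4 with $n=\mu$ gives $|\mathcal E'|\lesssim(\Lambda+t^{-2})\mathcal E$, and $\mathcal E(1)>0$. Therefore

$$t^{\mu/2}\|\partial U(t)\|_\infty\ge c_\theta\exp\Big(-C_1\int_1^t\Lambda\,ds\Big),$$

where $c_\theta>0$ and $C_1$ depends only on $\mu$.

If $\Lambda$ were integrable, this would give $\Lambda\ge\|\partial U\|_\infty\gtrsim t^{-\mu/2}\ge t^{-1}$, a contradiction. This proves 1.

Under the bound in 2 we have $\Lambda\lesssim\delta/t$, and so $\delta\,t^{\mu/2-1}\ge c_\theta t^{-O(\delta)}$. For $\mu<2$ and small $\delta$ this fails as $t\to\infty$. $\square$

*Remark* 4.2. The threshold agrees with a familiar heuristic, cf. [CLW98] and [WHU99]. Short waves act like radiation, whose density relative to that of the background is of order $t^{2-\mu}$. On $\mathbb R^3$ the waves spread out, and this obstruction disappears.

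*Remark* 4.3. Theorem 4.4 is formulated in our coordinates. It does not describe the later evolution and does not assert geodesic incompleteness. On $\mathbb R^3$ with $\mu\le1$, we make no claim about perturbations without compact support.

## A Appendix – Relation to Known Cases

### A.1 Integral values of $\mu$

Let $\gamma$ be the metric of the hyperbolic space $\mathbb H^\mu$, or of the line if $\mu=1$. Then $\mathcal R=0$, $\mathcal S=0$ are the vacuum equations for $g+R^2\gamma$. The background $\eta+t^2\gamma$ is flat, and $C=0$ is the wave map gauge relative to it.

Among $SO(1,\mu)$-invariant tensors, the blocks $U^{(\ell)}$ correspond to harmonics of degree $\ell$. This explains the operators $P_\ell$. The perturbations do not decay along $\mathbb H^\mu$, so the stability of Minkowski space does not apply to them.

### A.2 The case $\mu=2$

Here $\rho=-1/2$, and the Bessel functions in (2.7) are elementary. The substitution $v=tw$ turns $P_0w=0$ into the free wave equation. So on $\mathbb T^3$ the quantity $t\|\partial w\|_2$ does not decay for a non-zero linear wave with mean zero. Part 1 of Theorem 4.4 is the nonlinear form of this fact.
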